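\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}

\def\aut{\operatorname{Aut}}
\def\pic{\operatorname{Pic}}
\def\vol{\operatorname{vol}}
\def\td{\operatorname{td}}
\def\sym{\operatorname{Sym}}
\def\tr{\operatorname{tr}}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\O{\mathcal{O}}
\def\SS{\mathcal{S}}

\newenvironment{claimproof}{%
\par\vspace{.1in}\noindent\emph{Proof of Claim:}\space}{%
\hfill\(\diamondsuit\)\par\vspace{.1in}}


\title{Wild automorphisms and abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

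\begin{document}

\begin{abstract}
The wild automorphism conjecture of Reichstein, Rogalski, and Zhang is proven: in characteristic zero, an irreducible projective variety with an automorphism that preserves no proper nonempty closed subset is an abelian variety.
This removes the hypothesis of compound fundamental isotriviality from a theorem of Bell and Moosa.
The main step, which uses Mori theory and slope stability, excludes rationally connected fibrations over abelian varieties, whatever the entropy.
For varieties that are not uniruled, the recent nonvanishing and generalised abundance theorems are also used.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
An automorphism $\phi$ of a projective variety $X$ is {\em wild} if the only closed subsets it preserves are $\emptyset$ and $X$.
Reichstein, Rogalski, and Zhang~\cite{rrz} met such maps in their study of projectively simple rings, and their {\em wild automorphism conjecture} predicts that they exist only on abelian varieties.
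They proved this, in characteristic zero, for curves and surfaces, and showed that the Kodaira dimension is never positive.
Kirson~\cite{kirson} studied Kodaira dimension zero.
Oguiso and Zhang~\cite{oz} settled dimension three apart from automorphisms of zero entropy on Calabi--Yau threefolds, and Jia and Wang~\cite{jw} considered compact complex spaces of low dimension.
In arbitrary dimension, Bell and Moosa~\cite{bm} proved the conjecture when $(X,\phi)$ is {\em compound fundamental isotrivial}, that is, when it is a tower of equivariant fibrations each of whose generic fibres becomes a trivial dynamical system over its own function field.

We show that no hypothesis on the dynamics is needed.

\begin{theorem*}
Let $X$ be an irreducible projective variety over an algebraically closed field of characteristic zero.
If $X$ has a wild automorphism then $X$ is an abelian variety.
\end{theorem*}

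This is Theorem~\ref{main} below.
The maximal rationally connected fibration of $X$ divides the proof into two parts.
The base is not uniruled, and we show in Section~\ref{sec:cy} that it is an abelian variety.
There, and only there, we rely on two recent preprints of OpenAI, which establish nonvanishing~\cite{oa1} and generalised abundance~\cite{oa2}.
Most of the paper is devoted to the fibres, and to the following statement (Theorem~\ref{rc}), whose proof is independent of those preprints:
{\em if $X$ has a wild automorphism and is fibred in rationally connected varieties over an abelian variety, then $X$ is an abelian variety.}

The difficulty with the fibres is that $\phi$ may have positive entropy and may permute infinitely many extremal rays, so that there is no equivariant minimal model program.
Let us describe how we get around this.
In a minimal counterexample, every equivariant quotient of smaller dimension factors through the Albanese map.
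We first show that a $K_X$-negative extremal ray with infinite orbit has a semismall contraction, and that chains of its translates can be smoothed to a covering family of rational curves (Proposition~\ref{cover}).
From this we deduce that $K_X+tP$ is nef for large~$t$, where $P$ is a nef class built from eigenvectors of~$\phi^*$.
(In the case of zero entropy, nefness is relative to the Albanese map.)
We then decrease $t$ to the pseudoeffective threshold~$\tau$, and use the Harder--Narasimhan filtration of the tangent bundle to show that $K_X+\tau P$ is numerically trivial on the Albanese fibres (Proposition~\ref{threshold}).
This is absurd in positive entropy.
In zero entropy it brings us within reach of Cao's theorem~\cite{cao} on varieties with nef anticanonical class.

Several ideas come from earlier work.
The use of the hard Lefschetz theorem to constrain all but finitely many extremal rays is due to Wi\'sniewski~\cite{wis}, and the Hodge--Riemann relations for semismall maps to de Cataldo and Migliorini~\cite{dcm}.
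Lesieutre~\cite{les} showed that on a threefold an infinite orbit of contractible ruled surfaces forces an invariant fibration, and our treatment of positive entropy is a relative of his argument.
Claim~\ref{additive} is a form of a lemma of Dinh and Sibony~\cite{ds}, and Lemma~\ref{divisors} is a Jouanolou-type argument.
Our main tool in Section~\ref{sec:threshold} is the work of Campana and P\u aun~\cite{cp}, applied in a way that resembles Ou's in~\cite{ou}.

\bigskip
\section{Preliminaries on wild automorphisms}

\noindent
We may work over $\CC$.
Indeed, $(X,\phi)$ is defined over a countable algebraically closed field, which embeds in $\CC$.
Being an abelian variety is insensitive to extension of algebraically closed fields.
So is wildness, because the invariant closed subschemes with a given Hilbert polynomial are parametrised by a scheme of finite type.

For a smooth projective variety $X$ of dimension $n$, we write $N^1(X)$ for the real vector space of divisors modulo numerical equivalence, and $H$ for a very ample class.
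A curve class is {\em movable} if it is nonnegative on all effective divisors.
Thus a pseudoeffective class fails to be big exactly when it vanishes on some nonzero movable class.
By~\cite{bdpp}, $X$ is uniruled if and only if $K_X$ is not pseudoeffective.
Pseudoeffective classes remain so on a very general member $W$ of a family of subvarieties covering $X$, and hence movable classes on $W$ are movable on~$X$.

The {\em numerical dimension} $\nu(D)$ of a nef class $D$ is the largest $k$ with $D^k\cdot H^{n-k}>0$.
Higher powers of $D$ vanish against all effective cycles.
We often use the fact that a product of nef classes does not decrease when one factor is replaced by a nef class exceeding it by a pseudoeffective class.

The following is standard; compare~\cite{rrz} and~\cite[Section~2]{oz}.

\begin{lemma}
\label{basic}
Suppose $\phi$ is a wild automorphism of $X$.
\begin{enumerate}[(a)]
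\item
$X$ is smooth and every $\phi^m$, $m\geq1$, is wild.
No proper nonempty closed $\Sigma\subset X$ satisfies $\phi(\Sigma)\subseteq\Sigma$.
For every proper closed $\Sigma$ there is $j_0$ with $\bigcap_{j=0}^{j_0}\phi^{-j}(\Sigma)=\emptyset$.
\item
Equivariant coherent sheaves are locally free, and equivariant subsheaves of them are subbundles.
\item
A $\phi$-stable subfield of $\CC(X)$ that contains $\CC$ and is algebraically closed in $\CC(X)$ is the function field of a smooth equivariant surjection $X\to Y$, with connected fibres, onto a projective variety with a wild automorphism.
\item
A line bundle $L$ with $\phi^*L\cong L$ and $H^0(X,L)\neq0$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Singular loci, non-free loci and indeterminacy loci of equivariant objects are invariant.
Together with noetherianity this gives (a) and~(b).
In~(c), the closures of the general fibres of the corresponding rational map fill out a dense subset of a $\phi$-invariant subvariety of the Hilbert scheme of~$X$.
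Let $Y$ be its normalisation.
The map $X\dashrightarrow Y$ is equivariant, hence regular, so $Y$ is wild and the map is smooth.
For~(d), an eigenvector of $\phi^*$ in $H^0(X,L)$ has an invariant zero locus.
\end{proof}

Suppose now that $\psi$ is a wild automorphism of an abelian variety $A\neq0$.
Its linear part is unipotent~\cite[Theorem~7.2]{rrz}, so $\psi^*$ is unipotent on $\pic(A)\otimes\RR$.
Let $A_0\neq0$ be the identity component of the group fixed by the linear part.
Then $\psi(a+u)=\psi(a)+u$ for $a\in A$ and $u\in A_0$.

\begin{lemma}
\label{pic}
If $M\in\pic(A)\otimes\RR$ and $\psi^*M=M$, then $M$ is numerically trivial on~$A_0$.
\end{lemma}

\begin{proof}
We may assume that $M$ is a line bundle with $\psi^*M\cong M$.
Write $t_a$ for translation by~$a$.
The morphism $A\to\pic(A_0)$ given by $a\mapsto(t_a^*M)|_{A_0}$ is $\psi$-invariant, and hence constant.
So $M|_{A_0}$ is invariant under the translations of~$A_0$.
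\end{proof}

\bigskip
\section{Minimal counterexamples}
\label{sec:min}

\noindent
Our goal, from here to the end of Section~\ref{sec:rc}, is to show that a variety with a wild automorphism is abelian provided that it has a dominant rational map to an abelian variety with rationally connected general fibre.
{\em Throughout these sections, $(X,\phi)$ is a counterexample of least dimension~$n$.}
We are free to replace $\phi$ by a power.
We write $K$ for $K_X$.

The given map $\pi:X\to A$ is the Albanese map.
So it is smooth and equivariant for a wild automorphism $\psi$ of~$A$.
Let $F$ be a very general fibre and $r\geq1$ its dimension.
We have $A\neq0$, since an automorphism of a rationally connected variety has a fixed point by the holomorphic Lefschetz formula.
As the fibres are rationally connected, $\pic^0(X)=\pi^*\pic^0(A)$, and the kernel of $N^1(X)\to N^1(F)$ is $\pi^*N^1(A)$.

\begin{lemma}
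\label{prim}
Every subfield of $\CC(X)$ that contains $\CC$, is stable under a power of $\phi$, and has transcendence degree less than $n$, is contained in $\CC(A)$.
\end{lemma}

\begin{proof}
Pass to its algebraic closure in $\CC(X)$, and let $X\to Y$ be given by Lemma~\ref{basic}(c).
By the same lemma, the maximal rationally connected fibration of $Y$ is an equivariant morphism $Y\to Y_0$.
As $Y_0$ is not uniruled~\cite{ghs}, the map $X\to Y_0$ contracts~$F$.
We get an equivariant, hence regular, surjection $A\to Y_0$ with connected fibres.
Such a map is the quotient by an abelian subvariety.
By minimality $Y$ is then an abelian variety, so $X\to Y$ factors through~$\pi$.
\end{proof}

Here are three consequences.

\begin{lemma}
\label{divisors}
Let $\M$ be a $\phi$-stable set of movable classes, not all zero.
If $E$ is a prime divisor with $E\cdot\M=0$, then $E$ does not dominate~$A$.
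\end{lemma}

\begin{proof}
Suppose it does.
The divisors $\phi^{-j}(E)$, $j\geq0$, are distinct, by wildness.
They generate a finitely generated subgroup of $\pic(X)$, since $\phi^*$ satisfies a monic integer polynomial there.
So some nontrivial combination of them is the divisor of a function $h$, and $h\notin\CC(A)$.
Now the functions whose polar divisor vanishes on $\M$ form a $\phi$-stable field containing~$h$.
By Lemma~\ref{prim} it has transcendence degree~$n$.
So some big divisor vanishes on $\M$, which is impossible.
\end{proof}

\begin{lemma}
\label{nocover}
Suppose $P\in N^1(X)$ is $\pi$-nef, $\phi^*P=\lambda P$ for some $\lambda>0$, and $P|_F\not\equiv0$.
Then $X$ is not covered by a family of rational curves on which $P$ has degree zero.
\end{lemma}

\begin{proof}
Suppose there is such a family, and take its closure in the Chow variety.
Consider Campana's quotient of $X$ by the translates of this family under $\phi^j$, $|j|\leq m$.
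Its general fibres are the classes of points joined by chains of members of these families; see~\cite[IV.4]{kollar}.
The function fields of the quotients contain $\CC(A)$, are algebraically closed in $\CC(X)$, and decrease with~$m$.
They stabilise at a $\phi$-stable field of transcendence degree less than $n$, which is $\CC(A)$ by Lemma~\ref{prim}.
So $F$ is connected by such chains.
By~\cite[IV.3.13.3]{kollar}, every curve in $F$ is numerically a linear combination of components of the chains.
Being $\pi$-nef, $P$ vanishes on all these components.
Hence $P|_F\equiv0$.
\end{proof}

\begin{lemma}
\label{fields}
Let $q:X\to B$ be the composition of $\pi$ with an equivariant quotient $A\to B$ by an abelian subvariety.
If the general fibre $X_b$ has a nonzero vector field, then $F$ is Fano.
\end{lemma}

\begin{proof}
The image $\G$ of $q^*q_*T_{X/B}\to T_X$ is a nonzero subbundle, by Lemma~\ref{basic}(b).
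Along $X_b$ it is the tangent bundle to the orbits of $\aut^0(X_b)$.
By Rosenlicht's theorem its rational first integrals form a field of transcendence degree $n-\operatorname{rk}\G$.
This field lies in $\CC(A)$ by Lemma~\ref{prim}.
So $\G$ contains $T_{X/A}$ generically, and hence everywhere.
Thus the orbits are unions of fibres of $\pi$.
As $\aut^0(X_b)$ permutes these fibres, $F$ is homogeneous.
Being rationally connected, it is a flag variety by the Borel--Remmert theorem.
\end{proof}

\bigskip
\section{Extremal rays}
\label{sec:rays}

\noindent
In this section we assume that $\phi^*$ has infinite order on $N^1(X)/\pi^*N^1(A)$.
Let $R$ be a $K$-negative extremal ray, $g:X\to X'$ its contraction, and $E$ the union of the curves that $g$ contracts.
We identify $N^1(X')$ with $R^\perp\subset N^1(X)$.
A subscript $k$ will denote the translate by $\phi^k$, as in $R_k$, $g_k$, $E_k$.

The rays $R_k$ are distinct.
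Otherwise $E=X$ by wildness, and Lemma~\ref{prim} gives $\CC(X')=\CC(A)$.
But then $N^1(X)/\pi^*N^1(A)$ would be one-dimensional, and $\phi^*$ would act trivially on it.

Among the components of $E$ choose one, $V$, whose image $Z:=g(V)$ has the largest dimension~$z$.
Let $e$ be the codimension of $V$, and $\Phi$ a general fibre of $V\to Z$.
By a {\em line} we mean a rational curve with class in some $R_k$ and with anticanonical degree one.
Lines cannot degenerate.
So, by bend-and-break, only finitely many lines in a given ray join two distinct points.

\begin{lemma}
\label{semismall}
\begin{enumerate}[(a)]
\item
$e\geq1$, $z=n-2e$, and $\dim\Phi=e$.
\item
For every $y\in V$, the lines in $R$ that lie in $V$ and pass through $y$ sweep out a set of dimension at least~$e$.
\item
$\Phi\cdot V\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the product, over $i<n$, of the determinants of the maps
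$$x^{n-i}:H^i(X,\RR)\to H^{2n-i}(X,\RR).$$
It is a nonzero polynomial in $x\in N^1(X)$, invariant under $\phi^*$ up to sign.
It cannot vanish on the infinitely many hyperplanes $R_k^\perp$, so it does not vanish on~$R^\perp$.
Hence the pullback $x$ of some ample rational class on $X'$ satisfies the hard Lefschetz theorem.
It then satisfies the Hodge--Riemann relations too, by continuity along the ample classes $x+tH$, $t>0$.

We have $x^{z+1}[V]=0$ in cohomology.
So hard Lefschetz gives $z\geq n-2e$, that is, $\dim\Phi\leq e$.
In particular $e\geq1$.

We now repeat the proof of the Ionescu--Wi\'sniewski inequality.
By~\cite{kawamata}, $V$ is covered by rational curves in~$R$.
Among the components of the space of rational curves that have class in $R$ and cover $V$, choose one of least anticanonical degree~$\ell$.
It has dimension at least $n-3+\ell$.
Its members through a general $y\in V$ form a complete family of dimension at least $e+\ell-2$.
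By bend-and-break they sweep out a set of dimension at least $e+\ell-1$ in the fibre through~$y$.
Hence $\ell=1$ and $\dim\Phi=e$, proving~(a).
Since $\ell=1$ the whole family is complete, and the same count applies at every $y\in V$, proving~(b).

Finally, $[V]$ is a nonzero primitive class for $x$, so $V^2\cdot x^z\neq0$.
As $x^z[V]$ is a positive multiple of $[\Phi]$, this is~(c).
\end{proof}

\begin{proposition}
\label{cover}
For some $k,s\geq1$, there is a family of rational curves covering $X$ whose class lies in $R_k+R_{2k}+\dots+R_{sk}$.
\end{proposition}

\begin{proof}
We begin by finding a translate of $V$ that meets $V$ properly.

\begin{claim}
\label{proper}
For some $k\geq1$ there is a component $Y$ of $E\cap E_k$, contained in $V\cap V_k$, that is mapped generically finitely onto $Z$ by $g$ and onto $Z_k$ by~$g_k$.
\end{claim}

\begin{claimproof}
The sequence $\Phi\cdot V_k$, $k\in\mathbb Z$, satisfies an invertible linear recurrence, and is nonzero at $k=0$.
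So it is nonzero for infinitely many $k\geq1$.
For these $k$, some component $Y$ of $V\cap V_k$ maps onto~$Z$.

No three extremal rays are coplanar, so the hyperplanes $R^\perp\cap R_k^\perp$ of $R^\perp$ are distinct.
The polynomial $x\mapsto x^z\cdot Z$ on $R^\perp$ is not zero.
We may therefore choose $k$ as above, and $x\in R^\perp\cap R_k^\perp$, with $x^z\cdot Z\neq0$.

Let $Y'\supseteq Y$ be a component of $E\cap E_k$.
By maximality of $z$ it maps onto $Z$, and we write $z+a$ for its dimension.
Let $\xi$ be the pullback of an ample class under~$g_k$.
It is positive on $R$, and so is $g$-ample.
Hence $\xi^a\cdot x^z\cdot Y'$ is a positive multiple of $x^z\cdot Z$, and is nonzero.
All the factors are pulled back by $g_k$, so $g_k$ is generically finite on~$Y'$.
Since $\dim g_k(E_k)=z$, we get $a=0$, $Y'=Y$, and $g_k(Y)=Z_k$.
\end{claimproof}

Replacing $\phi$ by $\phi^k$, we assume that $k=1$.
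Thus $Y_i\subseteq V_i\cap V_{i+1}$ is generically finite over both $Z_i$ and $Z_{i+1}$.
The $Y_i$ are distinct, by wildness.
Every component of $E_i$ or $E_{i+1}$ through the generic point of $Y_i$ has image of dimension $z$, and so has codimension $e$ by Lemma~\ref{semismall}(a).
Also, $Y_i$ meets every component of a general fibre of $V_i\to Z_i$.
To see this, take the Stein factorisation $\widetilde V_i\to\widetilde Z_i\to Z_i$ of the normalisation of $V_i$, and note that the preimage of $Y_i$ dominates the irreducible variety~$\widetilde Z_i$.

Fix a countable field of definition for these data, and a generic point $y_0$ of~$Y_0$.
Given a generic point $y_{i-1}$ of $Y_{i-1}$, Lemma~\ref{semismall}(b) shows that the lines through it sweep out a component of a generic fibre of $V_i\to Z_i$.
So there is a line $L_i$ in $R_i$ joining $y_{i-1}$ to a generic point $y_i$ of $Y_i$.
Note that $y_i\neq y_{i-1}$.

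The chain $L_1\cup\dots\cup L_s$ defines a stable map $u_s$ of genus zero and without automorphisms.
Its $s-1$ nodes lie over $y_1,\dots,y_{s-1}$, and we give it two marked points, over $y_0$ and~$y_s$.
Let $\N_s$ be the analytic germ, at $u_s$, of the space of those two-pointed stable maps that send the first marked point into $E_0$ and the second into~$E_{s+1}$.
For an irreducible component $N$ of $\N_s$, let $W(N)$ be the Zariski closure of the union of the image curves.

\begin{claim}
\label{smoothing}
The general member of each component $N$ of $\N_s$ has irreducible domain, and $W(N)$ is irreducible and contains $Y_0,\dots,Y_s$.
If $s\geq2$ then $W(N)\supseteq W(N')$ for some component $N'$ of $\N_{s-1}$.
\end{claim}

\begin{claimproof}
Every component of the space of two-pointed stable maps of anticanonical degree $s$ has dimension at least $n-1+s$.
As $X$ is smooth, the two incidence conditions lower this by at most~$2e$.
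So $\dim N\geq z+s-1$.

Let $t_1,\dots,t_{s-1}$ be the smoothing parameters of the nodes.
Where they all vanish, the curve is a chain of lines in $R_1,\dots,R_s$.
Its nodes and marked points lie over points $y_i'\in E_i\cap E_{i+1}$ close to $y_i$, so that $y_i'\in Y_i$.
Moreover $g_i(y'_{i-1})=g_i(y'_i)$.
Hence any one of the $y_i'$ determines the others up to finitely many choices, and these determine the lines up to finitely many choices.
The common zero locus of the $t_j$ is therefore finite over each germ $(Y_i,y_i)$, and has dimension at most~$z$.

It follows that $\dim N=z+s-1$, that no $t_j$ vanishes identically on $N$, and that the common zero locus of the $t_j$ in $N$ has dimension~$z$.
So the general member is irreducible, which makes $W(N)$ irreducible, and $W(N)$ contains each~$Y_i$.

Suppose $s\geq2$, and take a component of $\{t_{s-1}=0\}\subset N$.
It has dimension $z+s-2$.
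Deleting the last line and marking the node maps it to $\N_{s-1}$.
This map is finite, by the reasoning above, so its image is a component $N'$.
Then $W(N')\subseteq W(N)$.
\end{claimproof}

Each $\N_s$ has finitely many components.
By K\"onig's lemma we can choose components $N_s$ of $\N_s$, for all $s$, with $W(N_1)\subseteq W(N_2)\subseteq\cdots$.
These irreducible varieties stabilise at a variety containing every $Y_i$, $i\geq0$.
But $\bigcup_{i\geq0}Y_i$ is Zariski dense, by wildness.
So $W(N_s)=X$ for large $s$, as desired.
\end{proof}

Combining this with Lemma~\ref{nocover}, we obtain:

\begin{corollary}
\label{positive}
If $P$ is as in Lemma~\ref{nocover}, then $P$ is positive on every $K$-negative extremal ray.
\end{corollary}

\bigskip
\section{The pseudoeffective threshold}
\label{sec:threshold}

\noindent
The nef classes that come from dynamics are usually neither big nor rational, so the standard results on thresholds do not apply to them.
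Our substitute is the next lemma.
It uses two facts.
The first is the reverse Khovanskii--Teissier inequality~\cite{lx,jl}: for nef classes $a,b,b'$ on a projective variety of dimension~$d$,
\begin{equation}
\label{rkt}
(a^d)\,(b^k\cdot b'^{\,d-k})\leq\binom dk(b^k\cdot a^{d-k})\,(a^k\cdot b'^{\,d-k}).
\end{equation}
The second is the theorem of Boucksom, Favre, and Jonsson~\cite{bfj} that the volume is continuously differentiable on the big cone.
Its derivative at $x$ in a nef direction $P$ is $d\cdot\sup\Lambda^{d-1}\cdot P$, where $\Lambda$ ranges over the nef classes on birational models for which $x-\Lambda$ is effective.
We omit pullbacks to birational models from the notation.

\begin{lemma}
\label{support}
Let $W$ be a smooth projective uniruled variety.
Suppose that $P$ and $K_W+t_0P$ are nef, where $t_0>0$.
Let $\tau>0$ be least such that $K_W+\tau P$ is pseudoeffective.
Then there is a movable class $\beta$ with $(K_W+\tau P)\cdot\beta=0$ and $P\cdot\beta>0$.
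\end{lemma}

\begin{proof}
Put $d=\dim W$, $t_1=t_0+1$, and $N=K_W+t_1P$.
Put $\nu=\nu(N)$ and $c=d-\nu$.
As $P\not\equiv0$ and $N-P$ is nef, $\nu\geq1$.
Let $S$ be a very general intersection of $c$ members of $|H|$.
Then $N|_S$ is big and $P|_S\not\equiv0$.
Let $\tau'\leq\tau$ be least such that $(K_W+\tau'P)|_S$ is pseudoeffective.
This class vanishes on a nonzero movable class $\beta$ on $S$, and $N\cdot\beta>0$ gives $P\cdot\beta>0$.
Since $\beta$ is movable on $W$, it suffices to prove that $\tau'=\tau$.
So we fix $t_2\in(\tau',t_1)$ and show that $K_W+t_2P$ is pseudoeffective.

Let $\delta>0$, and for $t\in[t_2,t_1]$ put
$$x_t=K_W+tP+\delta H,\qquad v(t)=\vol_W(x_t),\qquad u(t)=\vol_S(x_t|_S).$$
Suppose that $x_t$ is big, and that $\Lambda$ is nef with $x_t-\Lambda$ effective.
Then $N+\delta H-\Lambda$ is pseudoeffective, and $N^\nu\cdot P$ vanishes against nef classes.
Hence
$$\Lambda^c\cdot N^{\nu-1}\cdot P\leq(N+\delta H)^c\cdot N^{\nu-1}\cdot P=\delta^c\,H^c\cdot N^{\nu-1}\cdot P,$$
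and the last number is positive.
Apply~(\ref{rkt}) to $\Lambda,H,N$, with $k=c$, on divisors whose classes approximate multiples of~$P$.
We get
$$\Lambda^{d-1}\cdot P\leq\binom{d-1}{c}\delta^c\,\Lambda^{\nu-1}\cdot P\cdot H^c.$$
The suprema giving $v'(t)$ can be computed from a countable family of models and effective divisors, independent of $t$ and~$\delta$.
We may take $S$ in general position with respect to all of them.
Then $\nu\,\Lambda^{\nu-1}\cdot P\cdot H^c\leq u'(t)$.
Since $d\binom{d-1}c=\nu\binom dc$, we conclude that
$$v'(t)\leq\binom dc\delta^c\,u'(t)\qquad\text{whenever $x_t$ is big.}$$
Now $v(t_1)\geq\binom dc\delta^cN^\nu\cdot H^c$ and $u(t_1)=N^\nu\cdot H^c+O(\delta)$.
Integrating from $t$ to $t_1$, we find that, as long as $x_t$ is big,
$$v(t)\geq\binom dc\delta^c\big(u(t)-O(\delta)\big)\geq\binom dc\delta^c\Big(\vol_S\big((K_W+t_2P)|_S\big)-O(\delta)\Big).$$
For small $\delta$ the right side is positive, and it does not depend on~$t$.
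By continuity of the volume, $x_{t_2}$ is big.
Let $\delta$ tend to zero.
\end{proof}

We will use slope stability with respect to a real movable class~$\gamma$.
Harder--Narasimhan filtrations exist, and maximal and minimal slopes are additive under tensor products; see~\cite{gkp} or~\cite[Section~2]{cp}.
We need two theorems of Campana and P\u aun.
\begin{enumerate}[(CP1)]
\item
A foliation with positive minimal $\gamma$-slope has algebraic leaves~\cite[Theorem~1.1]{cp}.
\item
If $\Delta$ is an ample rational class and $K+\Delta$ is pseudoeffective, then $c_1(\F)\cdot\gamma\leq\Delta\cdot\gamma$ for every subsheaf $\F\subseteq T_X$.
\end{enumerate}
The second is a consequence of~\cite[Theorem~1.3]{cp}.
Represent $\Delta$ by a small multiple of a smooth divisor.
That theorem says that subsheaves of the orbifold tangent bundle, on an adapted cover, have nonpositive degree.
This bundle is a subsheaf of the pullback of $T_X$, with torsion quotient of class~$\Delta$.
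It remains to intersect it with the pullback of~$\F$.

We return to our minimal counterexample.

\begin{proposition}
\label{threshold}
Let $B_0$ be either $A$ or a point.
Suppose that $P\in N^1(X)$ and $K+t_0P$ are nef over $B_0$, for some $t_0>0$.
Let $\M$ be the cone of movable classes on $X$ that push forward to zero on $B_0$ and on which $P$ and $K$ vanish.
If $\M$ is nonzero and $\phi$-stable, then $(K+\tau P)|_F\equiv0$ for some $\tau>0$.
\end{proposition}

\begin{proof}
Fix $\alpha$ in the relative interior of $\M$.
A linear form that has constant sign on $\M$ and vanishes at $\alpha$ vanishes on~$\M$.
Let $B$ be the largest quotient of $A$ by an abelian subvariety such that $q_*\alpha=0$, where $q:X\to B$ is the induced map.
Then $q$ is equivariant, $q_*\M=0$, and $B$ dominates~$B_0$.
Every effective divisor on $A$ is pulled back from an ample divisor on a quotient.
So Lemma~\ref{divisors} gives:
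\begin{equation}
\label{vertical}
\text{an effective divisor vanishing on $\alpha$ has its class in $q^*N^1(B)$.}
\end{equation}

Apply Lemma~\ref{support} to a very general fibre of $q$, and put $G=K+\tau P$.
We get a movable class $\beta$ on $X$ with
$$q_*\beta=0,\qquad G\cdot\beta=0,\qquad -K\cdot\beta=\tau P\cdot\beta>0.$$
For each $\epsilon>0$ there is an ample class $M$ on $B$ such that $G+\epsilon H+q^*M$ is big and $\tau P+\epsilon H+q^*M$ is ample.
Hence (CP2) gives
\begin{equation}
\label{bound}
c_1(\F)\cdot\gamma'\leq\tau P\cdot\gamma'
\end{equation}
for all $\F\subseteq T_X$ and all movable $\gamma'$ with $q_*\gamma'=0$.

Let $T=T_{X/A}$, so that $c_1(T)=-K$.
By~(\ref{bound}), every subsheaf of $T$ has nonpositive degree on~$\M$, while $T$ itself has degree zero.
Let $\SS$ be the set of saturated subsheaves of $T$ of $\alpha$-degree zero.
These have degree zero on all of $\M$, so $\phi$ permutes~$\SS$.

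\begin{claim}
\label{jh}
Modulo $q^*N^1(B)$, there are only finitely many classes $c_1(\F)$ with $\F\in\SS$.
\end{claim}

\begin{claimproof}
Choose a maximal chain $0=\G_0\subset\dots\subset\G_l=T$ in $\SS$.
Subsheaves of $\G_i/\G_{i-1}$ have nonpositive $\alpha$-degree, and a nonzero one of degree zero has full rank.
Given $\F\in\SS$, the degrees of the sheaves
$$\F_i:=(\F\cap\G_i)/(\F\cap\G_{i-1})\subseteq\G_i/\G_{i-1}$$
add up to zero, so they all vanish.
Hence either $\F_i=0$, or $c_1(\G_i/\G_{i-1})-c_1(\F_i)$ is effective and vanishes on~$\alpha$.
Now use~(\ref{vertical}).
\end{claimproof}

Replacing $\phi$ by a power, we assume that it fixes each of these classes modulo $q^*N^1(B)$.
Put $\gamma=\alpha+\beta$.

\begin{claim}
\label{posslope}
The minimal $\gamma$-slope $\mu$ of $T$ is positive.
\end{claim}

\begin{claimproof}
Let $\F$ be the part of the Harder--Narasimhan filtration of $T$ with positive slopes.
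It has the largest degree among the subsheaves of $T$, and is contained in every saturated subsheaf of that degree.
In particular,
$$c_1(\F)\cdot\gamma\geq-K\cdot\gamma=\tau P\cdot\beta>0.$$
But $c_1(\F)\cdot\beta\leq\tau P\cdot\beta$ by~(\ref{bound}), and $c_1(\F)\cdot\alpha\leq0$.
Hence $\F\in\SS$.
So $\phi^*\F$ has the same rank and the same $\gamma$-degree as $\F$, which forces $\phi^*\F=\F$.

The Lie bracket $\bigwedge^2\F\to T/\F$ vanishes by comparison of slopes, so $\F$ is a foliation.
By~(CP1) its rational first integrals form a field of transcendence degree $n-\operatorname{rk}\F$.
This field is $\phi$-stable, so $\F=T$ by Lemma~\ref{prim}.
\end{claimproof}

For a line bundle $L$ on $X$, let $\rho(L)$ be the rank of the restriction map $H^0(X,L)\to H^0(F,L|_F)$.

\begin{claim}
\label{jets}
There is a constant $C$ such that $\rho(L)\leq C(1+L\cdot\gamma)^r$ whenever $\rho(L)>0$.
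\end{claim}

\begin{claimproof}
Let $\I$ be the subsheaf generated by $H^0(X,L)$ in the bundle of $s$-jets of $L$ along the fibres of~$\pi$.
It has nonnegative degree, and it has rank $\rho(L)$ if $s$ is large.
The order of vanishing filters $\I$, with graded pieces $\I_j\subseteq\sym^jT^*\otimes L$.
Let $\rho_j$ be the rank of $\I_j$.
Its degree is at most $\rho_j(L\cdot\gamma-j\mu)$.
Hence $\sum_jj\rho_j\leq\rho(L)\,L\cdot\gamma/\mu$.
So at least half of $\rho(L)=\sum_j\rho_j$ comes from indices $j\leq2L\cdot\gamma/\mu$.
As $\rho_j\leq\binom{j+r-1}{r-1}$, the claim follows.
\end{claimproof}

Suppose, toward a contradiction, that $G|_F\not\equiv0$.
As $G|_F$ is pseudoeffective, $a:=G\cdot H^{r-1}\cdot F>0$.
For each rational $\delta>0$ choose a $\QQ$-divisor $G_\delta$ such that $G_\delta-G$ and $G+\delta H-G_\delta$ are ample.
It is big on the generic fibre $X_\eta$ of~$q$.

Let $E$ be a prime divisor dominating~$A$.
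We check that the asymptotic order of vanishing $\sigma$ of the systems $|mG_\delta|$ on $X_\eta$ along $E$ is zero.
For small $\delta'$ the class $G_\delta-G_{\delta'}$ is ample, so the corresponding order for $G_{\delta'}$ is at least~$\sigma$; see~\cite[III.1]{nak}.
Hence $G_{\delta'}-\sigma E$ is effective modulo $q^*N^1(B)$, and $\sigma E\cdot\alpha\leq\delta'H\cdot\alpha$.
Let $\delta'$ tend to zero.
Since $E\cdot\alpha>0$ by Lemma~\ref{divisors}, we get $\sigma=0$.

So for some sufficiently divisible $m$, the fixed part of $|mG_\delta|$ on $X_\eta$ has degree at most $ma/2$ against $H^{r-1}\cdot F$.
Choose $M$ on $B$ so ample that the sections of $mG_\delta+q^*M$ span those on~$X_\eta$.
Let $\Lambda$ be the free part of $|mG_\delta+q^*M|$ on a resolution of its base locus.
Then $\Lambda\cdot H^{r-1}\cdot F\geq ma/2$.

Put $L=mG_\delta+q^*M+m\delta H$.
The sections of $kL$ include those of $k(\Lambda+m\delta H)$, and $|\Lambda+m\delta H|$ defines a birational morphism onto its image.
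Therefore
$$\liminf_{k\to\infty}\frac{r!\,\rho(kL)}{k^r}\geq(\Lambda+m\delta H)^r\cdot F\geq\frac a2\,m^r\delta^{r-1}.$$
On the other hand $G\cdot\gamma=0$, so $L\cdot\gamma\leq2m\delta\,H\cdot\gamma$.
Claim~\ref{jets} now bounds $a$ by a constant multiple of $\delta$, the constant being independent of~$\delta$.
This is the desired contradiction.
\end{proof}

\bigskip
\section{Rationally connected fibres}
\label{sec:rc}

\noindent
We now eliminate the minimal counterexample.
The spectral radius of $\phi^*$ on $N^1(X)$ is at least one, and we consider the two possibilities in turn.

\begin{proposition}
\label{zero}
The spectral radius of $\phi^*$ on $N^1(X)$ is not equal to one.
\end{proposition}

\begin{proof}
Suppose it is.
By Kronecker's theorem we may assume, after passing to a power, that $\eta:=\phi^*-1$ is nilpotent.
Let $q:X\to B:=A/A_0$ be the induced map, and let $X_b$ denote its fibres.
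Define
$$\varpi:N^1(X)\to N^1(A),\qquad\varpi(x)=\pi_*\big(x\cdot\td_r(T_{X/A})\big).$$
This map is equivariant and defined over $\QQ$.
It is a left inverse to $\pi^*$, because $\chi(\O_F)=1$.
Put $H'=H-\pi^*\varpi(H)$, and let $k\geq0$ be largest such that $\eta^kH'\neq0$.
As $\psi$ maps cosets of $A_0$ to one another by translations, on every $X_b$ we have
\begin{equation}
\label{growth}
(\phi^j)^*H\equiv H+\sum_{i=1}^k\binom ji\eta^iH'.
\end{equation}

Suppose first that $k=0$.
Fix $x_0\in X$, and consider the set of $x\in X$ for which some isomorphism $X_{q(x_0)}\to X_{q(x)}$ takes $x_0$ to $x$ and preserves the numerical class of~$H$.
This set is nonempty and constructible, and it is $\phi$-invariant by~(\ref{growth}).
By wildness it is dense, and its interior is all of~$X$.
So the $X_b$ are homogeneous.
By the Borel--Remmert theorem, the general $X_b$ is the product of $A_0$ and a flag variety of dimension~$r$.
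The relative anticanonical fibration of $X$ over $B$ then gives a $\phi$-stable field of transcendence degree $n-\dim A_0$ that is not contained in~$\CC(A)$.
This contradicts Lemma~\ref{prim}.

So $k\geq1$, and Section~\ref{sec:rays} applies.
The class $D:=\eta^kH'$ is rational and $\phi$-invariant, and it is nef on every $X_b$ by~(\ref{growth}).
Since $\varpi(D)=0$, we have $D|_F\not\equiv0$.
Note that
\begin{equation}
\label{notbig}
\text{no $\phi$-invariant class $N\in N^1(X)$ is nef and big on $F$.}
\end{equation}
Indeed, for such an $N$ we would have $D\cdot N^{r-1}\cdot F>0$, whereas the invariant class $N^{r-1}\cdot F$ vanishes on the image of~$\eta$.

By Corollary~\ref{positive} and rationality, $D$ is bounded below by a positive constant on the lines that generate the $K$-negative extremal rays.
By the relative cone theorem, $K+t_0D$ is $\pi$-nef for some $t_0>0$.
By~(\ref{notbig}), $K+(t_0+1)D$ vanishes on a nonzero movable class on $F$, and then so do $D$ and~$K$.
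Proposition~\ref{threshold}, with $B_0=A$ and $P=D$, gives $K+\tau D=\pi^*M$ for some $M\in N^1(A)$.

Applying $\varpi$, we see that $M=\varpi(K)$.
Computed in the Chow ring, $\varpi(K)$ is a $\psi$-invariant element of $\pic(A)\otimes\QQ$.
So $M$ is trivial on $A_0$, by Lemma~\ref{pic}.
Hence $-K_{X_b}\equiv\tau D|_{X_b}$ is nef.
Cao's theorem~\cite[Theorem~1.2]{cao} says that the Albanese map of a projective manifold with nef anticanonical class is locally trivial.
So $X_b$ is locally trivial over its coset of~$A_0$.
If $F$ has no nonzero vector fields, then those of $A_0$ have unique local lifts to the general $X_b$, and these glue.
Thus Lemma~\ref{fields} applies either to $\pi$ or to $q$, and $F$ is Fano.
This contradicts~(\ref{notbig}), with $N=-K$.
\end{proof}

\begin{proposition}
\label{posent}
The spectral radius of $\phi^*$ on $N^1(X)$ is not greater than one.
\end{proposition}

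\begin{proof}
Suppose it is.
By the Perron--Frobenius theorem for the nef cone, applied to $\phi$ and $\phi^{-1}$, there are nonzero nef classes $D_\pm$ with
$$\phi^*D_\pm=\lambda_\pm D_\pm,\qquad0<\lambda_-<1<\lambda_+.$$
Neither class is pulled back from $A$, since $\psi^*$ is unipotent.
So Section~\ref{sec:rays} applies, and both are positive on every $K$-negative extremal ray, by Corollary~\ref{positive}.
Put $P=D_++D_-$, $p_\pm=\nu(D_\pm)$, and $h=\nu(P)$.
We choose $H$ so that $H-P$ is ample.

\begin{claim}
\label{additive}
$h=p_++p_-$.
\end{claim}

\begin{claimproof}
Clearly $p_\pm\leq h\leq p_++p_-$.
Put $c=n-h$ and $u_i=D_+^i\cdot D_-^{h-i}\cdot H^c$.
As $P$ is big on a general intersection of $c$ members of $|H|$, we have $u_{p_+}=D_+^{p_+}\cdot P^{h-p_+}\cdot H^c>0$.
Similarly $u_{h-p_-}>0$.
Suppose that $h-p_-<p_+$.
Then $u_{p_+-1}>0$, by the Khovanskii--Teissier inequalities.
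Put $\Theta=D_+^{p_+-1}\cdot D_-^{h-p_+}$, and for ample $x_1,\dots,x_c$ consider the ratio of positive numbers
$$\frac{\Theta\cdot D_+\cdot x_1\cdots x_c}{\Theta\cdot D_-\cdot x_1\cdots x_c}.$$
If $c\geq1$, the bilinear form $\Theta\cdot y\cdot y'\cdot x_2\cdots x_c$ has exactly one positive eigenvalue, by the Hodge index theorem.
It vanishes identically on the span of $D_+$ and $D_-$, so some nontrivial combination of them lies in its radical.
Hence the ratio is independent of $x_1$, and by symmetry it is constant.
But replacing each $x_i$ by $\phi^*x_i$ multiplies it by $\lambda_-/\lambda_+\neq1$.
This is a contradiction, also when $c=0$.
\end{claimproof}

We now obtain an upper and a lower bound for the same intersection number.
Let $R$, $g$, $V$, $Z$, $e$ be as in Section~\ref{sec:rays}.
Let $L$ be a line in $R$, and put $\epsilon=(P\cdot L)/(H\cdot L)>0$.

\begin{claim}
\label{upper}
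$h\geq2e$, and $P^{h-e}\cdot H^{n-h}\cdot V\leq C\epsilon^e\,H^{n-e}\cdot V$ for a constant $C$ depending only on~$n$.
\end{claim}

\begin{claimproof}
Let $\Gamma$ be an $n$-dimensional component of $V\times_ZV$ dominating the first factor.
We use superscripts $1,2$ for the two pullbacks to~$\Gamma$.
Put $a_\pm=D_\pm/(D_\pm\cdot L)$ and $a=a_++a_-$.
As $a_+-a_-$ lies in $R^\perp$, it is pulled back by $g$, and its two pullbacks to $\Gamma$ agree.
Hence
$$a^{(1)}+a^{(2)}=2\big(a_+^{(1)}+a_-^{(2)}\big).$$
The right side has numerical dimension at most $p_++p_-=h$.
So for $h-e<j\leq n-e$,
$$(a^{(1)})^j\cdot(a^{(2)})^e\cdot(H^{(1)})^{n-e-j}=0.$$
Since $a$ is $g$-ample, this number is a positive multiple of $a^j\cdot H^{n-e-j}\cdot V$.
As a multiple of $a$ exceeds $P$ by a nef class, $P^j\cdot H^{n-e-j}\cdot V=0$ too.
That is, the polynomial
$$w(s):=(H+sP)^{n-e}\cdot V$$
has degree at most $h-e$.

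Every $x\in N^1(X)$ can be written as $(x\cdot L)\xi+y$, with $\xi$ fixed and $y\in R^\perp$.
Since $y^{n-2e+1}\cdot V=0$, the polynomial $x^{n-e}\cdot V$ is divisible by $(x\cdot L)^e$.
Hence $w(s)=(1+\epsilon s)^ew_0(s)$, where $w_0$ is a nonzero polynomial of degree at most $h-2e$.
On $[0,1]$ we have $0<w_0(s)\leq w(s)\leq2^nw(0)$.
So the coefficients of $w_0$ are at most $Cw(0)$ in absolute value, with $C$ depending only on~$n$.
The coefficient of $s^{h-e}$ in $w$ is $\epsilon^e$ times that of $s^{h-2e}$ in $w_0$, and the claim follows.
\end{claimproof}

\begin{claim}
\label{lower}
There are a proper closed subset $\Sigma\subset X$ and a constant $c_0>0$ such that
$$P^{h-e}\cdot H^{n-h}\cdot V\geq c_0\,H^{n-e}\cdot V$$
for every irreducible subvariety $V\not\subseteq\Sigma$ of codimension $e\leq h$.
\end{claim}

\begin{claimproof}
Let $I\subseteq X\times|H|^{n-h}$ be the universal complete intersection, and $S$ its general fibre over $|H|^{n-h}$.
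The class $P|_S$ is big.
So there are $c_1\in(0,1)$ and an effective $\QQ$-divisor $\Delta$ on $I$ such that $(P-c_1H-\Delta)|_S$ is nef.
Let $\Sigma$ be the set of points of $X$ whose fibre in $I$ lies in the support of~$\Delta$.

The preimage of $V$ in $I$ is irreducible.
If $V\not\subseteq\Sigma$, it is not contained in this support, and so neither is any component of $V\cap S$, for general~$S$.
Hence $P-c_1H$ is pseudoeffective on each such component, and we may take $c_0=c_1^h$.
\end{claimproof}

If $V\not\subseteq\Sigma$, the two claims bound $\epsilon$, and hence $P\cdot L$, from below by a positive constant independent of~$R$.
In general, Lemma~\ref{basic}(a) gives $j_0$, depending only on $\Sigma$, such that $\phi^j(V)\not\subseteq\Sigma$ for some $0\leq j\leq j_0$.
Since $P\cdot\phi^j(L)\leq\lambda_+^{j_0}P\cdot L$, we again get a uniform lower bound for $P\cdot L$.
As $K\cdot L=-1$, the cone theorem shows that $K+t_0P$ is nef for some $t_0>0$.

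\begin{claim}
\label{nonbig}
$N:=K+(t_0+1)P$ is not big.
\end{claim}

\begin{claimproof}
As $\phi^*$ is unipotent on $\pic^0(X)\otimes\RR$, the classes $D_\pm$ lift to eigenvectors in $\pic(X)\otimes\RR$.
The canonical bundle is invariant.
So we may regard $N$ as a sum of eigenvectors in $\pic(X)\otimes\RR$, and form $M=\pi_*(N^{r+1})\in\pic(A)\otimes\RR$ in the Chow ring.
Then $M$ is a sum of eigenvectors of the unipotent map $\psi^*$, so $\psi^*M=M$.
By Lemma~\ref{pic}, $M$ has degree zero on a curve in~$A_0$.
Hence the nef class $N$ is not big on the preimage of a general translate of this curve.
These preimages cover $X$, so $N$ is not big.
\end{claimproof}

So $N$, and with it $P$ and $K$, vanishes on a nonzero movable class.
The cone of such classes is $\phi$-stable, since a movable class kills $P$ if and only if it kills both $D_+$ and~$D_-$.
Proposition~\ref{threshold}, with $B_0$ a point, gives
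$$K+\tau D_++\tau D_-=0\quad\text{in }N^1(X)/\pi^*N^1(A).$$
But the three terms lie in the eigenspaces of $1$, $\lambda_+$, and $\lambda_-$, and the last two are nonzero.
This is a contradiction.
\end{proof}

Propositions~\ref{zero} and~\ref{posent} together show that there is no counterexample.

\begin{theorem}
\label{rc}
Suppose $X$ is an irreducible complex projective variety with a dominant rational map to an abelian variety whose general fibre is rationally connected.
If $X$ has a wild automorphism then $X$ is an abelian variety.
\end{theorem}

\bigskip
\section{Calabi--Yau manifolds}
\label{sec:cy}

\noindent
It remains to deal with the base of the maximal rationally connected fibration.
We start with a fixed point theorem.
Recall that the {\em dynamical degree} $d_k$ of an automorphism $\phi$ of a compact K\"ahler manifold $(Y,\omega)$ of dimension $n$ is its spectral radius on $H^{k,k}(Y)$.
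It is also the limit of the $m$th roots of $\int(\phi^m)^*\omega^k\wedge\omega^{n-k}$.

\begin{proposition}
\label{periodic}
Suppose that $H^{0,j}(Y)=0$ for $0<j<n$, and that $d:=\max_kd_k>1$.
Then $\phi$ has a periodic point.
\end{proposition}

\begin{proof}
Let $p$ be least with $d_p=d$, so that $0<p<n$.
We will show that for $q\neq p$, every eigenvalue of $\phi^*$ on $H^{p,q}(Y)$ has modulus less than~$d$.
It follows that
$$\sum_q(-1)^q\tr\big((\phi^m)^*\,\big|\,H^{p,q}(Y)\big)\neq0$$
for some $m\geq1$.
By the holomorphic Lefschetz formula~\cite{ab} for $\Omega^p_Y$, the map $\phi^m$ then has a fixed point.

We need some linear algebra.
Work with $(p,q)$-forms on $\CC^n$, with the standard metric and its dual Lefschetz operator~$\Lambda$.
For $\theta\in[0,1]^n$, let $\Theta$ be the operator that multiplies $dz_I\wedge d\bar z_J$ by
$$\sum_{i\in I\cap J}\theta_i-\sum_{i\notin I\cup J}\theta_i.$$
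We claim that there is $c>0$, independent of $\theta$, such that
\begin{equation}
\label{gap}
\langle\Theta u,u\rangle\leq(p-c)|u|^2\qquad\text{whenever }\Lambda^pu=0.
\end{equation}
The eigenvalues of $\Theta$ are at most $p$.
By compactness it suffices to see that $\Lambda^p$ is injective on the eigenspace of~$p$.
This space is spanned by the $dz_I\wedge d\bar z_J$ for which $I\subseteq J$, $\theta=1$ on $I$, and $\theta=0$ outside~$J$.
Such a pair $(I,J)$ is determined by $J\setminus I$, and $\Lambda^p$ maps the corresponding form to a nonzero multiple of $d\bar z_{J\setminus I}$.
This proves~(\ref{gap}).

Now let $q\neq p$, and let $\eta\in H^{p,q}(Y)$ be an eigenvector with eigenvalue~$\mu$.
For $m\geq1$ and $t\in\RR$ put $\Omega_t=\omega+e^t(\phi^m)^*\omega$.
Let $\|\eta\|_t$ be the least $L^2$-norm, with respect to $\Omega_t$, of a representative of~$\eta$.
It is attained by the harmonic representative~$u_t$.
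The form $\Lambda^pu_t$ is harmonic of type $(0,q-p)$, so it vanishes.
At each point, the eigenvalues $\theta_i$ of $d\Omega_t/dt$ relative to $\Omega_t$ lie in $[0,1]$.
Differentiating the norm at its minimiser, and using~(\ref{gap}), we get
$$\frac d{dt}\|\eta\|_t^2=-\int\langle\Theta u_t,u_t\rangle\,\Omega_t^n\geq-(p-c)\|\eta\|_t^2.$$

Fix $\kappa>0$ so small that $d_ke^{-k\kappa}\leq de^{-p\kappa}$ for all~$k$.
This is possible as $d_k<d$ for $k<p$.
Then, as $m\to\infty$,
$$\int\Omega_{-\kappa m}^n\leq d^me^{-p\kappa m+o(m)}.$$
Choose a fixed closed form that pairs nontrivially with~$\eta$.
Its pointwise norm is bounded independently of $m$ and $t$, since $\Omega_t\geq\omega$.
By the Cauchy--Schwarz inequality, $\|\eta\|_t^2\int\Omega_t^n$ is bounded below by a positive constant.
Therefore
$$\|\eta\|_0^2\geq e^{-(p-c)\kappa m}\|\eta\|^2_{-\kappa m}\geq d^{-m}e^{c\kappa m-o(m)}.$$
On the other hand, if $u$ is a fixed representative of $\eta$, then $\mu^{-m}(\phi^m)^*u$ is another.
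Its pointwise norm for $\Omega_0\geq(\phi^m)^*\omega$ is $O(|\mu|^{-m})$.
So
$$\|\eta\|_0^2\leq|\mu|^{-2m}d^me^{o(m)}.$$
Comparing the two bounds gives $|\mu|^2\leq d^2e^{-c\kappa}<d^2$, as desired.
\end{proof}

We now invoke the two recent theorems mentioned in the Introduction.
We need only the following special cases.
\begin{itemize}
\item
{\em Nonvanishing}~\cite{oa1}; see also the survey~\cite{caopaun}.
If $Y$ is a smooth complex projective variety and $K_Y$ is pseudoeffective, then $\kappa(Y)\geq0$.
\item
{\em Generalised abundance}~\cite{oa2}.
If $Y$ is a smooth complex projective variety with $K_Y\sim0$, then every nef divisor on $Y$ is numerically equivalent to a semiample $\QQ$-divisor.
\end{itemize}

\begin{proposition}
\label{nonuniruled}
A complex projective variety $X$ that is not uniruled and has a wild automorphism is an abelian variety.
\end{proposition}

\begin{proof}
By~\cite{bdpp} and nonvanishing, some multiple of $K_X$ has a nonzero section.
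So $K_X$ is torsion, by Lemma~\ref{basic}(d).
In this situation Oguiso and Zhang~\cite[Section~2]{oz} prove the following, using the Beauville--Bogomolov decomposition and a lemma of Kirson.
A finite \'etale cover of $X$ is the product of an abelian variety and some strict Calabi--Yau manifolds, each of which has a wild automorphism; and if there are no Calabi--Yau factors then $X$ is an abelian variety.

Suppose then that $\phi$ is a wild automorphism of a strict Calabi--Yau manifold~$Y$.
So $Y$ is simply connected, $K_Y\sim0$, and $H^{0,j}(Y)=0$ for $0<j<\dim Y$.
By Proposition~\ref{periodic}, $d_1=1$.
Passing to a power, we may assume that $\phi^*$ is unipotent on the finitely generated free group $\pic(Y)$.
Let $k\geq0$ be largest such that $D:=(\phi^*-1)^kH$ is nonzero.
Then $\phi^*D\cong D$, and $D$ is nef, being the limit of $k!\,j^{-k}(\phi^j)^*H$.
By generalised abundance, a positive multiple of $D$ has a nonzero section.
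This contradicts Lemma~\ref{basic}(d).
\end{proof}

We can now put the two parts together.

\begin{theorem}
\label{main}
Let $X$ be an irreducible projective variety over an algebraically closed field of characteristic zero.
If $X$ has a wild automorphism then $X$ is an abelian variety.
\end{theorem}

\begin{proof}
We may work over $\CC$.
By Lemma~\ref{basic}(c), the maximal rationally connected fibration of $X$ is a morphism onto a projective variety $Y$ with a wild automorphism.
As $Y$ is not uniruled~\cite{ghs}, it is an abelian variety, by Proposition~\ref{nonuniruled}.
Now apply Theorem~\ref{rc}.
\end{proof}

Together with the description of wild automorphisms of abelian varieties in~\cite{rrz} and~\cite{bm}, Theorem~\ref{main} shows that every wild automorphism of a projective variety in characteristic zero has zero entropy and is compound fundamental isotrivial.
The first property was conjectured in~\cite{oz}, and the second is the statement to which~\cite{bm} reduced the problem.

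\begin{thebibliography}{99}

\bibitem{ab}
M.~F. Atiyah and R.~Bott, {\em A Lefschetz fixed point formula for elliptic complexes. II. Applications}, Ann. of Math. (2) {\bf 88} (1968), 451--491.

\bibitem{bm}
J.~Bell and R.~Moosa, {\em Wild automorphisms and compound isotriviality}, arXiv preprint, June 2026.

\bibitem{bdpp}
S.~Boucksom, J.-P. Demailly, M.~P\u aun, and T.~Peternell, {\em The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. {\bf 22} (2013), 201--248.

\bibitem{bfj}
S.~Boucksom, C.~Favre, and M.~Jonsson, {\em Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. {\bf 18} (2009), 279--308.

\bibitem{cp}
F.~Campana and M.~P\u aun, {\em Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 129} (2019), 1--49.

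\bibitem{cao}
J.~Cao, {\em Albanese maps of projective manifolds with nef anticanonical bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 52} (2019), 1137--1154.

\bibitem{caopaun}
J.~Cao and M.~P\u aun, {\em Jet estimates and canonical non-vanishing: a survey}, arXiv:2612.21064.

\bibitem{dcm}
M.~A. de Cataldo and L.~Migliorini, {\em The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 35} (2002), 759--772.

\bibitem{ds}
T.-C. Dinh and N.~Sibony, {\em Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J. {\bf 123} (2004), 311--328.

\bibitem{ghs}
T.~Graber, J.~Harris, and J.~Starr, {\em Families of rationally connected varieties}, J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

\bibitem{gkp}
D.~Greb, S.~Kebekus, and T.~Peternell, {\em Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), 536--570.

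\bibitem{jw}
J.~Jia and L.~Wang, {\em Wild automorphisms of compact complex spaces of lower dimensions}, arXiv:2211.12245.

\bibitem{jl}
C.~Jiang and Z.~Li, {\em Algebraic reverse Khovanskii--Teissier inequality via Okounkov bodies}, Math. Z. {\bf 305} (2023); arXiv:2112.02847.

\bibitem{kawamata}
Y.~Kawamata, {\em On the length of an extremal rational curve}, Invent. Math. {\bf 105} (1991), 609--611.

\bibitem{kirson}
A.~Kirson, {\em Wild automorphisms of varieties with Kodaira dimension 0}, Ann. Univ. Ferrara {\bf 56} (2010), 327--333.

\bibitem{kollar}
J.~Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{lx}
B.~Lehmann and J.~Xiao, {\em Correspondences between convex geometry and complex geometry}, \'Epijournal G\'eom. Alg\'ebrique {\bf 1} (2017); arXiv:1607.06161.

\bibitem{les}
J.~Lesieutre, {\em Some constraints on positive entropy automorphisms of smooth threefolds}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 51} (2018), 1507--1547.

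\bibitem{nak}
N.~Nakayama, {\em Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem{oz}
K.~Oguiso and D.-Q. Zhang, {\em Wild automorphisms of projective varieties, the maps which have no invariant proper subsets}, arXiv:2002.04437.

\bibitem{oa1}
OpenAI, {\em Log abundance in characteristic zero}, preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{oa2}
OpenAI, {\em Numerical semiampleness of nef adjoint divisors}, preprint, 3 October 2026, \texttt{github.com/openai/math}.

\bibitem{ou}
W.~Ou, {\em On generic nefness of tangent sheaves}, Math. Z. {\bf 304} (2023).

\bibitem{rrz}
Z.~Reichstein, D.~Rogalski, and J.~J. Zhang, {\em Projectively simple rings}, Adv. Math. {\bf 203} (2006), 365--407.

\bibitem{wis}
J.~A. Wi\'sniewski, {\em Cohomological invariants of complex manifolds coming from extremal rays}, Asian J. Math. {\bf 2} (1998), 289--301.

\end{thebibliography}

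\end{document}
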